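\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Universality of the Zero Temperature Structure Factor
of a 3-Dimensional Elastic Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ground state of a 3-dimensional elastic medium with scalar
displacements, pinned by piecewise parabolic potentials with random phases.
We prove that the structure factor diverges as $S(k)\sim Ak^{-3}$ and that
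the coefficient is universal. A single constant $0<A<\infty$ describes every
periodic lattice, every periodic choice of finite range springs, and every
distribution of pinning strengths bounded away from zero, however weak or
strong. Elastic anisotropy enters only through a linear change of
coordinates. In all of these media the mean square relative displacement at
distance $r$ grows as $(A/\pi^2)\ln r$. The proof rests on an exact formula
for the correlation between displacement and pinning force, as a sum over
the chords of a loop-erased random walk.
\end{abstract}

\maketitle

Weak point disorder is believed to turn a flux line lattice or a charge
density wave into a Bragg glass, a dislocation free phase in which the mean
square displacement grows logarithmically with distance \cite{early,GLD}.
In 3 dimensions Giamarchi and Le Doussal predicted $S(k)\sim Ak^{-3}$, with
a coefficient independent of the microscopic model \cite{GLD}. Their
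expansion in $4-d$ has since been carried to two and three loops
\cite{LWC,HW}. McNamara, Middleton and Zeng tested the prediction by
computing exact ground states on two lattices, and found the coefficients
$1.08(5)$ and $1.01(4)$ \cite{MMZ}; see also Ref.~\cite{NR}. The best
rigorous bound for periodic disorder that we know of in the literature is
due to Dembin, Elboim, Hadas and Peled: displacements in a box of side $L$
are at most of order $L^{1/4}$ \cite{DEHP}.

Here we prove the $k^{-3}$ law, and the universality of $A$, for piecewise
parabolic pinning. The ground state problem reduces to finding the closest
point of a lattice whose Voronoi cell is known to be a zonotope \cite{zono}.
We compute the covariance of this cell from Shephard's tiling
\cite{Shephard}, a device that de Jong and Shokrieh used for the mean square
radius of the Voronoi cell of a flow lattice \cite{dJS}. The answer
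(Lemma~\ref{exact}) involves loop-erased random walk, which had earlier been
related to charge density waves at depinning \cite{depin}.
Lemmas~\ref{hit}--\ref{unique} adapt the known theory of this walk
\cite{Kozma,SS,Cai,CLS} to the inhomogeneous walks of unbounded range that
arise here, and we include their proofs. In particular, the argument for
Lemma~\ref{unique} is that of Cai \cite{Cai} and of Cai, Li and Shiraishi
\cite{CLS}, which is applied to universality of the walk in
Ref.~\cite{univ}. We then show that the sum over chords passes to the
scaling limit, and extract $S(k)$.

The medium is a set of sites in $\mathbb R^3$, periodic under a lattice
$\cL$, with finitely many sites in a cell of volume $v$. The sites are
joined into a connected network by periodic springs $J_{xy}=J_{yx}\ge0$ of
finite range. A nonempty periodic set $P$ of sites is pinned. With periodic
boundary conditions on $L^3$ cells, the energy is
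\begin{equation}\label{H}
H=\frac12\sum_{\{x,y\}}J_{xy}(u_x-u_y)^2
 +\frac12\sum_{x\in P}\kappa_x\dist(u_x-\beta_x,\mathbb Z)^2 .
\end{equation}
The phases $\beta_x$ are uniform on $[0,1)$, the strengths $\kappa_x$ have
any common law on $[\kappa_0,\infty]$ with $\kappa_0>0$, and all are
independent. The value $\kappa_x=\infty$ imposes $u_x\in\beta_x+\mathbb Z$,
as for a surface on a random substrate. The ground state is almost surely
unique up to an integer shift.

The elastic tensor $\Sigma$ is defined by letting $\frac12q\cdot\Sigma q$ be
the least spring energy per unit volume among configurations
$q\cdot x+\text{periodic}$. Choose periodic weights $w_x$ whose sum over a
cell is $v$, for example the volume per site. With an overline for the
disorder average, the structure factor of the ground state is
\begin{equation}\label{Sdef}
S_L(k)=\frac1{vL^3}\,
\overline{\Big|\sum_xw_xu_xe^{ik\cdot x}\Big|^2},\qquad
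S(k)=\lim_{L\to\infty}S_L(k_L).
\end{equation}
Here $k_L\to k$ through the wave vectors allowed by the boundary conditions,
and $k$ is not in the reciprocal lattice of $\cL$.

\begin{theorem}
There is a constant $0<A<\infty$ such that, for every medium described
above, the limit $S(k)$ exists and
\begin{equation}\label{main}
S(k)=[A+o(1)]\,\frac{\sqrt{\det\Sigma}}{(k\cdot\Sigma k)^{3/2}},
\qquad k\to0 .
\end{equation}
In particular $k^3S(k)\to A$ when $\Sigma$ is isotropic. For any $\Sigma$
and any site $x$,
\begin{equation}\label{real}
\lim_{L\to\infty}\overline{(u_{x+r}-u_x)^2}
=\Big[\frac A{\pi^2}+o(1)\Big]\ln|r|,\qquad r\in\cL,\ |r|\to\infty .
\end{equation}
\end{theorem}

We first eliminate the continuous variables. Let
$\phi_x\in\beta_x+\mathbb Z$ be the center of the well occupied at $x\in P$.
At fixed $\phi$, Eq.~(\ref{H}) describes a spring network in which an extra
vertex, held at $\phi_x$, is tied to each $x\in P$. Minimizing over $u$
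leaves $\frac12(\phi,K\phi)$, where $K$ is the Laplacian of a connected
network on $P$ with conductances $c_{xy}\ge0$. Let $K^0$ be the Laplacian of
the springs $J$. The minimizer and the pinning force $F=K\phi$ are
characterized by
\begin{equation}\label{balance}
K^0u=F\ \text{on }P,\qquad K^0u=0\ \text{off }P,\qquad
\phi_x=u_x+F_x/\kappa_x .
\end{equation}
The ground state minimizes $(\phi,K\phi)$ over $\beta+\mathbb Z^P$.

The average over phases can be done on any finite connected network. For a
subgraph $B$ put $c(B)=\prod_{e\in B}c_e$. Let $\cT$ be a random spanning
tree with probabilities $c(\cT)/Z$, and let $\pi_e=\Prob(e\in\cT)$. Its path
$\gamma$ from $x$ to $y$ is a loop-erased random walk, and we write
$a\prec b$ for the order along it. Consider the connected spanning subgraphs
that have two more edges than a tree and contain three internally disjoint
paths from $a$ to $b$, and let $Z\,\Theta(a,b)$ be their total weight.
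Finally, for a vertex set $Y$ define the reduced conductances $c_Y$ by
\[
\cE_Y(f)=\min_{h=f\text{ on }Y}(h,Kh)
=\sum_{\{a,b\}\subset Y}c_Y(a,b)[f(a)-f(b)]^2 .
\]
This energy increases with $Y$. We use the standard theory of spanning trees
and loop-erased walks as given in Refs.~\cite{LP,LL}.

\begin{lemma}\label{exact}
Let $D(a,b)=c_{ab}^2(\frac14-\frac16\pi_{ab})+\frac12\Theta(a,b)\ge0$. For
every real function $f$, the averages over the phases satisfy
\begin{align}
\overline{(F,f)^2}&=\sum_{\{a,b\}}D(a,b)[f(a)-f(b)]^2,\label{theta}\\
\overline{(\phi_x-\phi_y)(F,f)}&=\frac1{12}\E\,I(\gamma,f),\qquad
I(\gamma,f)=\sum_{a\prec b}c_\gamma(a,b)[f(a)-f(b)],\label{chord}\\
\overline{(F,f)^2}&\ge\frac1{12}\E\sum_{a\prec b}
c_\gamma(a,b)\,\cE_{\gamma[a,b]}(f).\label{lower}
\end{align}
\end{lemma}

\begin{proof}
Orient the edges. Let $\mathcal Z$ be the set of forces of the form
$(F,f)=\sum_ej_e\nabla_ef$ with $|j_e|\le c_e/2$. If $K\phi\in\mathcal Z$,
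adding an integer vector $s$ to $\phi$ changes the energy by
$\sum_e[j_e\nabla_es+\frac12c_e(\nabla_es)^2]\ge0$. Conversely, a ground
state obeys $(F,f)\le\frac12\sum_ec_e|\nabla_ef|$ for indicator functions,
and hence for all $f$ by integration over level sets. This says that
$F\in\mathcal Z$. Since $\phi$ is uniform modulo integers and constants, $F$
is uniform on $\mathcal Z$.

Fix generic numbers $\omega_e$ and represent $F$ by the admissible flow $j$
that maximizes $\sum_e\omega_ej_e$. Its unsaturated edges contain no cycle,
and for almost every $F$ they form a spanning tree. Every other edge has
$j_e=\sigma_ec_e/2$, where $\sigma_e$ is the sign of the circulation of
$\omega$ around the cycle that $e$ closes in the tree. Conversely, each flow
of this form is the unique maximizer for its $F$. Thus $\mathcal Z$ is tiled
by parallelepipeds, with volumes proportional to $c(\cT)$. We may sample $F$
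by choosing $\cT$ and then independent uniform flows on its edges.

The diagonal terms of $\overline{(F,f)^2}$ give the first part of $D$. Cross
terms come only from pairs $e,e'\notin\cT$, and we group them by the
subgraph $\cT+e+e'$. If this has two edge disjoint cycles, the sum over $e$
is the sum of a gradient around a cycle and vanishes. Otherwise it has three
arms from some $a$ to some $b$. Let $\omega_1,\omega_2,\omega_3$ be the sums
of $\omega$ along them. The edges $e,e'$ lie on different arms, and the sum
of $\sigma_e\sigma_{e'}\nabla_ef\,\nabla_{e'}f$ is
\[
[f(a)-f(b)]^2\sum_{i,j,l\text{ distinct}}
\operatorname{sgn}(\omega_i-\omega_l)\operatorname{sgn}(\omega_j-\omega_l)
=2[f(a)-f(b)]^2 .
\]
With the factor $\frac14$ from $j_ej_{e'}$, this proves Eq.~(\ref{theta}).

Let $Z_Y$ be the total weight of spanning forests rooted on $Y$. A
\emph{chord} of $Y$ is a simple path that meets $Y$ exactly at its two ends.
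Erasing the loops from an excursion from $a$ to $b$ gives
$c_Y(a,b)=\sum_\chi c(\chi)Z_{Y\cup\chi}/Z_Y$, summed over chords $\chi$
from $a$ to $b$. Likewise $\Prob(\gamma)=c(\gamma)Z_\gamma/Z$. For a cycle
put $\mu(\cC)=c(\cC)Z_\cC/Z$, so that
$\sum_{\cC\ni e}\mu(\cC)=c_e(1-\pi_e)$. Three arms can be read as a cycle
and a chord in three ways. Subtracting the chords that are edges of the
cycle itself, we rewrite Eq.~(\ref{theta}) as
\begin{equation}\label{cycle}
\overline{(F,f)^2}=\frac1{12}\sum_ec_e^2(\nabla_ef)^2
+\frac16\sum_\cC\mu(\cC)\,\cE_\cC(f).
\end{equation}

Polarize this identity against a function $g$ with $Kg=\delta_x-\delta_y$,
for which $(F,g)=\phi_x-\phi_y$. The current $c_e\nabla_eg$ is the mean
signed number of crossings of $e$ by $\gamma$. So the first term supplies
the chords in Eq.~(\ref{chord}) that are edges of $\gamma$. In the second
term $\cE_\cC(g,f)=h(x)-h(y)$, where $h$ is the harmonic extension of $f$
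from $\cC$. By Wilson's algorithm this is the mean of $f(a)-f(b)$, where $a$
and $b$ are the roots of $x$ and $y$ in the random forest rooted on $\cC$.
When $a\ne b$, the cycle and the forest contain exactly two paths from $x$
to $y$, each having the unused arc as a chord. This supplies the remaining
chords, with coefficient $\frac1{12}$.

The same correspondence, with $\cE_\cC\ge\cE_{\gamma[a,b]}$, bounds the part
of Eq.~(\ref{lower}) that comes from these remaining chords by the second
term of Eq.~(\ref{cycle}). The edges of $\gamma$ are covered by the first
term, since $\Prob(e\in\gamma)\le\pi_e$ and
$\pi_e\cE_e(f)=c_e(\nabla_ef)^2$.
\end{proof}

We turn to the infinite medium and make three normalizations. We multiply
$H$ by a constant so that $\sum_yJ_{xy}\le\frac12$. We move the sites by a
periodic displacement so that $K^0$ annihilates linear functions. This
changes $w_x$ in Eq.~(\ref{Sdef}) by a periodic factor $1+O(k)$, which we
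will allow. Lastly we change coordinates linearly so that $\Sigma$ is
$\rho/2$ times the identity, where $\rho$ is the density of $P$.
Equations~(\ref{main}) and (\ref{real}) are covariant under this change.
Until the end of the proof we fix arbitrary strengths
$\kappa_x\ge\kappa_0$; the constants $c,C$ do not depend on this choice.

If $\phi=\delta_y$ in Eq.~(\ref{balance}), then $u_z$ is the probability
that a walk on the springs, started at $z$, is absorbed at the extra vertex
of $y$. Also $c_{xy}=-F_x\le\sum_zJ_{xz}u_z$. Absorption within a bounded
number of steps has probability bounded below, so $c_{xy}\le Ce^{-c|x-y|}$
and $\sum_yc_{xy}\le\frac12$. Let $X$ be the walk on $P$ with the symmetric
transition matrix $p=1-K$. We write $G$ for its Green function and $\tau_Y$
for its hitting time of $Y$. Note that $c_Y(a,b)$ is the probability that
the walk from $a$ first returns to $Y$ at $b$. We need the bounds
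\begin{equation}\label{walk}
\E_x(\diam X[0,t])^m\le C_mt^{m/2},\qquad p_t(x,y)\le Ct^{-3/2},\qquad
G(x,y)\asymp\frac1{1+|x-y|}.
\end{equation}
The first is Burkholder's inequality, since Eq.~(\ref{balance}) shows that
$X$ is a martingale. The second follows from Nash's inequality \cite{CKS},
since $K$ dominates the connected periodic network obtained at
$\kappa\equiv\kappa_0$. The third holds for the Green function $G^0$ of the
periodic springs \cite{KU}, and $G=G^0+1/\kappa$ on $P$.

For each vector $q$ there is a periodic $\chi$ with
$K^0[(q\cdot x)^2+\chi]=-q^2\one_P$, because $K^0(q\cdot x)^2$ is periodic
with the same mean as the right side. By Eq.~(\ref{balance}),
\begin{equation}\label{cov}
\sum_yp(x,y)[q\cdot(y-x)]^2=q^2+(K\tilde\chi)(x),\qquad
\tilde\chi\ \text{bounded}.
\end{equation}
The last term sums to $O(\sqrt t)$ in mean square norm over $t$ steps. Hence
$X_{n^2t}/n$ converges to standard Brownian motion $W$, from any converging
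rescaled starting points. (The scale $n$ is a real parameter throughout.)
The local limit theorem also holds, with limit $1/\rho$ times the Gaussian
density. Indeed, the spectral theorem bounds the energy of $p_t(x,\cdot)$ by
$Ct^{-5/2}$, so the rescaled densities are precompact in $L^2$. They
therefore converge in $L^2$, and pointwise by the Chapman--Kolmogorov
equation.

We use a partial loop erasure, following Cai \cite{Cai}. Fix a finite set
$B_0$. Stop the walk at an independent time $T$ with
$\Prob(T\ge t)=(1-n^{-2})^t$, which we call killing at scale $n$. Starting
from $s_0=0$, put $\eta_i=X(s_i)$ and $B_{i+1}=B_i\cup\{\eta_i\}$. If
$\eta_i\in B_i$, let $t_i=s_i$. Otherwise let $t_i$ be the last visit to
$\eta_i$ before the walk next enters $B_i$ or is killed. Put $s_{i+1}=t_i+1$
and continue until $t_i=T$. We call the path $\eta$ the \emph{skeleton}. For
$B_0=\emptyset$ it is the usual loop erasure, denoted $\gamma^T$.

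The probability of a walk factorizes over the steps of $\eta$ and the loops
$X[s_i,t_i]$. Given $\eta$, these loops are therefore independent. The $i$th
is trivial if $\eta_i\in B_i$, and is otherwise a loop at $\eta_i$ avoiding
$B_i$, chosen in proportion to its weight. Call a path
\emph{$(\epsilon,n)$-hittable} if
\[
\Prob_z(\tau_\sigma>C_0\epsilon n^2)\le C_0\epsilon^\alpha
\]
for every segment $\sigma$ of diameter at least $\epsilon^{1/4}n$ and every
site $z$ within $\epsilon n$ of $\sigma$.

\begin{lemma}\label{hit}
There are $C_0$ and $0<\alpha\le1$ such that, for $1/n\le\epsilon\le1$, any
starting point and any $B_0$, the skeleton is $(\epsilon,n)$-hittable with
probability at least $1-C_0\epsilon$.
\end{lemma}

\begin{proof}
The idea is that the loops attached to a set of small capacity cannot
account for the time that the walk spends near it. Let $Y$ lie in a ball of
radius $R\ge1$. Let $e$ be its equilibrium measure, of total mass $\cp Y$,
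and let $h=Ge$ be its hitting probability. The weight of closed paths at $y$
that meet $Y$ is
\[
Q(y)=\sum_{b\in Y}\Prob_y(X(\tau_Y)=b)\,G(b,y).
\]
By Eq.~(\ref{walk}), $G(z,b)G(b,y)\le C_1G(z,y)[G(z,b)+G(b,y)]$ with
$C_1\ge1$. Sum this against $e(z)$, use $h(b)=1$, and sum over $b$ with the
hitting distribution. The result is
\[
Q(y)\le C_1\sum_ze(z)G(z,y)^2+C_1h(y)Q(y).
\]
With $U=\{h\ge1/(2C_1)\}\supset Y$, it follows that
\begin{equation}\label{twocap}
\sum_{y\in\text{ball}\setminus U}Q(y)\le CR\cp Y,\qquad
\xi(U)\le2C_1\sqrt{(\xi,G\xi)\cp Y}
\end{equation}
for every measure $\xi$. The second bound is Cauchy--Schwarz applied to
$(\xi,Ge)$.

We may assume that $\epsilon$ is small. Let $\ell=\lceil\epsilon n\rceil$
and $r_j=2^j\ell$ for $1\le j\le N=\lfloor\frac12\log_2(1/\epsilon)\rfloor$.
Call the scale $j$ \emph{good} after time $t$ if
$\diam X[t,t+2r_j^2]\le\Lambda r_j$ and the occupation measure $\xi_j$ of
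the window $[t+r_j^2,t+2r_j^2)$ has $(\xi_j,G\xi_j)\le\Lambda r_j^3$. Good
scales before $t$ are defined by reflecting these intervals. For a large
constant $\Lambda$, in either direction,
\begin{equation}\label{bad}
\Prob(\text{at least $N/4$ scales are not good})\le2^{-9N}.
\end{equation}
To see this, split $[t,t+2r_N^2]$ at the times $t+2r_j^2$, and let $d_jr_j$
be the diameter of the $j$th piece. Put $N_j=0$ if $d_j\le\Lambda/4$ and
$\xi_j$ obeys its bound. Otherwise let $N_j$ be the least integer $s\ge1$
with $d_j\le2^{s/2}\Lambda/4$. Every scale outside $\bigcup_j[j,j+N_j)$ is
good, by summing a geometric series. Equation~(\ref{walk}) gives
$\E(\xi_j,G\xi_j)\le Cr_j^3$ and bounds all moments of $d_j$. So for large
$\Lambda$ the mean of $2^{40N_j}$, given the earlier pieces, is at most $2$.
Markov's inequality gives Eq.~(\ref{bad}).

Call the walk \emph{regular} if $T\le n^2/\epsilon$, no time interval of
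length $8\epsilon n^2$ in $[0,T]$ has diameter $\epsilon^{1/4}n/2$ or more,
and fewer than $N/4$ scales fail to be good before, or after, each multiple
of $\ell^2$ up to $2n^2/\epsilon$ (whenever the intervals involve no
negative times). By a union bound, the walk is regular with probability at
least $1-C\epsilon$.

For a segment $\sigma$ with an endpoint $\eta_i$, put
$Y_j=\sigma\cap B(\eta_i,\Lambda r_j)$, and call $j$ \emph{thin} if
$\cp Y_j\le\delta_0r_j$. Suppose that $\eta$ has a segment of diameter at
least $\epsilon^{1/4}n/2$ with $N/2$ or more thin scales at an endpoint.
Condition on $\eta$ and fix such a segment. We treat the case that $i$ is
its first index; the other case is symmetric.

The mean number of visits to $y$ by a loop at $\eta_l\notin B_l$ equals the
weight of closed paths of the killed walk at $y$ that visit $\eta_l$ and
avoid $B_l$. These families of paths are disjoint for different $l$. Thus
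all loops based in $Y_j$ together visit $y\notin Y_j$ at most $Q(y)$ times
on average. Let $E_j$ be the event that they make $r_j^2/2$ or more visits
to $B(\eta_i,\Lambda r_j)\setminus U$, where $Q$ and $U$ refer to $Y_j$. For
small $\delta_0$, Eq.~(\ref{twocap}) gives $\Prob(E_j\mid\eta)\le\frac14$
at thin scales.

Now suppose that the walk is regular, and let $t$ be the last multiple of
$\ell^2$ not after $s_i$. The loops of $\sigma$ cover a time longer than
$8\epsilon n^2\ge2r_N^2$, so they cover every window after $t$. At a good
scale, the positions in the window and the base points of their loops all
lie in $B(\eta_i,\Lambda r_j)$. If the scale is also thin,
Eq.~(\ref{twocap}) gives $\xi_j(U)\le r_j^2/2$ for small $\delta_0$, and so
$E_j$ occurs. Regularity therefore forces $E_j$ at more than half of the
thin scales, which has conditional probability at most $\frac12$. Hence the
probability that such a segment exists is at most twice the probability that
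the walk is not regular, and so at most $C\epsilon$.

Suppose that there is no such segment. Let $\diam\sigma\ge\epsilon^{1/4}n$,
and let $z$ be within $\epsilon n$ of $\eta_i\in\sigma$. One of the two
parts into which $i$ cuts $\sigma$ has at least half this diameter, so
$\cp Y_j>\delta_0r_j$ at $N/2$ or more scales. From $B(\eta_i,2\Lambda r_j)$
a walk hits $Y_j$ with probability at least $c\cp Y_j/r_j$. It does so after
time $Mr_j^2$ with probability at most $C\cp Y_j/(\sqrt M\,r_j)$. For a
large fixed $M$ it therefore hits within $Mr_j^2$ steps with probability at
least $c'>0$. Apply Eq.~(\ref{bad}) to an independent walk from $z$. Except
with probability $2^{-9N}$, it is in $B(\eta_i,2\Lambda r_j)$ at time
$r_j^2$ for $N/4$ of these scales. This gives $cN$ successive trials in
disjoint time intervals, all before time $C\epsilon n^2$. They all fail with
probability at most $(1-c')^{cN}$, a power of $\epsilon$.
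\end{proof}

From now on $\gamma$ is the loop erasure of the infinite walk from $x$. A
ball of radius $R$ is hit from distance $d$ with probability at most $CR/d$.
So for $1\le R\le n$, with probability $1-C\sqrt{R/n}$, the walk avoids
$B(x,\sqrt{Rn})$ from time $T$ on, and avoids $B(x,R)$ after first leaving
the larger ball. On this event
\begin{equation}\label{couple}
\begin{gathered}
\text{$\gamma$ and $\gamma^T$ agree until they leave $B(x,\sqrt{Rn})$,}\\
\text{and neither returns to $B(x,R)$ afterwards.}
\end{gathered}
\end{equation}
Use Lemma~\ref{hit} with $n=MR$ and $\epsilon=1/M$, and Eq.~(\ref{couple})
with inner radius $\epsilon^{1/2}n$. Uniformly in $R\ge1$, we obtain
\begin{equation}\label{escape}
\lim_{M\to\infty}\E\max_{z\in B(x,R)}
\Prob_z\big(X\text{ does not hit $\gamma$ before leaving }B(x,MR)\big)=0 .
\end{equation}
In particular, an independent walk almost surely hits $\gamma$.

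We can now take the thermodynamic limit. Consider a large box, with all
sites outside it merged into one vertex. By Wilson's algorithm and
Eq.~(\ref{escape}), the subtree of $\cT$ spanned by three given sites
converges in law to a finite random tree. The same limit is obtained with
periodic boundary conditions. Indeed, the probability that $\cT$ contains
given edges is a determinant of transfer currents. These are formed from
gradients of $G^0+1/\kappa$ and have the same limits in both geometries (on
the torus they are Riemann sums over the Brillouin zone). The limiting
probabilities of the finite subtrees add up to one, so no mass is lost.

Removing two of the three arm edges at $a$ gives
\[
\Theta(a,b)=\frac16\sum_{x\ne y}c_{ax}c_{ay}\,
\Prob(ax,ay\notin\cT;\ \text{$b$ is the median of $a,x,y$ in $\cT$}).
\]
So in both geometries $D(a,\cdot)$ converges in $\ell^1$ to the same limit,
which we again call $D$. For finitely supported $f$ and $g$, apply
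Eq.~(\ref{chord}) in boxes, with $(F,g)=(\phi,Kg)$. In the limit,
\begin{equation}\label{Dform}
\cD(g,f):=\sum_{\{a,b\}}D(a,b)[g(a)-g(b)][f(a)-f(b)]
=\frac1{12}\sum_x(Kg)(x)\,\E_xI(\gamma,f).
\end{equation}
The passage to the limit uses $|I|\le\sum_a|f(a)|$, the local agreement of
the loop-erased walks with $\gamma$, and Eq.~(\ref{escape}).

We will evaluate this on $f_n=f(\cdot/n)$, where $f$ is smooth with compact
support, and on starting points with $|x|=O(n)$. Testing $\cE_Y$ on smooth
bumps of width comparable to $\ell\ge1$ gives, for every $Y$ and every cube
$\Box$ of side $\ell$,
\begin{equation}\label{cond}
\sum_{a\in Y\cap\Box}\ \sum_{b\in Y,\ |b-a|\ge\ell}c_Y(a,b)\le C\ell .
\end{equation}

\begin{lemma}\label{short}
(a) There is $\alpha'>0$ such that, for $1/n\le\delta\le1$,
\[
\E_x\sum_{a\prec b,\ |a-b|\le\delta n}c_\gamma(a,b)|f_n(a)-f_n(b)|
\le Cn\delta^{\alpha'} .
\]
Without the restriction on $|a-b|$, the mean is at most $Cn$.

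(b) For killing at scale $n$ and every $\delta>0$,
\[
\lim_{\epsilon\to0}\limsup_{n\to\infty}
\Prob\big(\exists\,a\prec b:\ |a-b|\le\epsilon n,\
\diam\gamma^T[a,b]\ge\delta n\big)=0 .
\]
\end{lemma}

\begin{proof}
(a) Fix an integer $\ell\le n$. Let $d_t=\diam X[t-\ell^2,t]$, with negative
times omitted. Let $E_t$ be the event that one of the last exit times $t_i$
of $\gamma$ lies in $[t-\ell^2,t)$. In the loop erasure of $X[0,t]$, take
the shortest initial segment whose last exit time is at least $t-\ell^2$. It
ends within $d_t$ of $X_t$, and on $E_t$ it is never hit from time $t$ on.

Take $t=T$ with killing at a scale $m\ge2n$, and put
$\epsilon=\sqrt{\ell/m}$. Except with probability $C\sqrt\epsilon$, we have
$d_T\le\epsilon m$ and $|X_T-x|\ge2\epsilon^{1/4}m$. Lemma~\ref{hit} then
shows, for some $\alpha'>0$,
\[
m^{-2}\sum_{t\le m^2}\Prob(E_t)\le C(\ell/m)^{8\alpha'} .
\]
Let $\mathcal N_\ell$ count the cubes of a grid of side $\ell$ that meet
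$\gamma\cap\supp f_n$. Then
\[
\ell^2\mathcal N_\ell\le C\sum_t(1+d_t/\ell)^3\,\one_{E_t}\,
\one\{X[t-\ell^2,t]\text{ meets }\supp f_n\}.
\]
By Eq.~(\ref{walk}), the last event has probability at most
$C(n^2/t)^{3/2}$. Apply H\"older's inequality, with exponents
$8,8,\frac43$, to the range $t\le4n^2$ and to each range $m^2/4<t\le m^2$
with $m=4n,8n,\dots$. A range contributes at most
$Cm^2(\ell/m)^{\alpha'}(n/m)^{9/4}$. Summing, we find
$\E\mathcal N_\ell\le C(n/\ell)^{2-\alpha'}$. By Eq.~(\ref{cond}), pairs at
distances in $[\ell,2\ell)$ contribute at most $C\mathcal N_\ell\ell^2/n$,
and pairs closer than $1$ contribute at most $C\mathcal N_1/n$. Sum over
dyadic $\ell\le\delta n$. Pairs farther apart than $n$ are covered directly
by Eq.~(\ref{cond}).

(b) This argument follows Kozma \cite{Kozma}. For small $\lambda$, with
probability close to one, $T\le n^2/\lambda$ and every time interval of
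length $\lambda n^2$ in $[0,T]$ has diameter less than $\delta n/10$. Along
any path, beginning from its start, mark the successive first vertices at
distance at least $\delta n/10$ from the previous mark. On the above event,
$\gamma^T$ has at most $\lambda^{-2}$ marks, and they cut it into pieces of
diameter at most $3\delta n/10$.

If $a,b$ are as in the statement, the first mark after $a$ is left for the
last time at least $\lambda n^2$ steps before $b$ is. At every intermediate
time $t$ the following event $E'_t$ occurs: $t\le T$, and $X[t,T]$ comes
within $\epsilon n$ of, but never hits, an initial segment of the loop
erasure of $X[0,t]$ that ends at one of its first $\lambda^{-2}$ marks.
Since $\Prob(T\ge t)=n^2\Prob(T=t)$, Lemma~\ref{hit} and the strong Markov
property give $\sum_t\Prob(E'_t)\le Cn^2\lambda^{-2}\epsilon^\alpha$ for
small $\epsilon$. So $\lambda n^2$ of these events occur with probability at
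most $C\lambda^{-3}\epsilon^\alpha$. Let $\epsilon\to0$ and then
$\lambda\to0$.
\end{proof}

\begin{lemma}\label{unique}
Let the walk start at $x_n$, with $x_n/n\to x$, and be killed at scale $n$.
The set $\gamma^T/n$ converges in law, in the Hausdorff metric, to a random
compact set $\Gamma$ whose law does not depend on the medium.
\end{lemma}

\begin{proof}
Take independent killed walks whose rescaled starting points tend to
$z_1,\dots,z_s$. Form their skeletons in turn, each time letting $B_0$ be
the union of the earlier ones, and let $Y_n$ be the union of all. The sets
$Y_n/n$ are tight. Apply Skorokhod's theorem along a subsequence, jointly to
these sets and to the indicators of the failures in Lemma~\ref{hit} for
$\epsilon=2^{-l}$. By the Borel--Cantelli lemma we may assume that, almost
surely, $Y_n/n\to Y$ and, for every large $l$, the skeletons are
$(2^{-l},n)$-hittable for all large $n$. Each limit skeleton has positive
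diameter, since it contains both ends of a Brownian path.

An independent walk that comes within $o(n)$ of $Y_n$ thus hits it within
$o(n^2)$ steps, with probability tending to one. It follows that
\begin{equation}\label{hitconv}
\big(\tau_{Y_n}/n^2,\ X(\tau_{Y_n})/n\big)\to\big(\tau_Y,W(\tau_Y)\big)
\end{equation}
in law, jointly with the path and on bounded time intervals, from any
converging starting points. In particular $h_Y(z)=\E_ze^{-\tau_Y}$ is
continuous. It equals $1$ exactly on $Y$.

Give a rooted loop of length $t$ the mass $(1-n^{-2})^t/t$ times its
probability, and let $m_n(Y,V)$ be the mass of loops meeting both $Y$ and
$V$. The total weight of killed loops based at $a$ that avoid a set is the
exponential of the mass of loops that visit $a$ and avoid that set
\cite{LL}. Multiplying over the independent loops attached to the skeletons,
\begin{equation}\label{avoid}
\Prob(\text{all $s$ walks avoid }V)=\E\,\Phi_n(Y_n,V),\qquad
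\Phi_n(Y,V)=\one_{Y\cap V=\emptyset}\,e^{-m_n(Y,V)} .
\end{equation}
Define $\Phi$ in the same way from Brownian bridges of duration $t$ rooted
at $z$, with the measure $e^{-t}(2\pi t)^{-3/2}dz\,dt/t$. It is symmetric in
its two arguments.

The rescaled loop measure converges to this one, on loops that meet a fixed
ball and have diameter bounded below. This follows from the invariance
principle and the local limit theorem, in which $1/\rho$ cancels the density
of roots. Short loops and distant roots are controlled by
$\Prob_x(X_t=x,\ \diam X[0,t]\ge r)\le C_mt^{-3/2}(\sqrt t/r)^m$, which
follows from Eq.~(\ref{walk}) on cutting the loop in half. Loops that come
within $o(n)$ of $Y_n$ without hitting it have vanishing mass. To see this,
note that the first three quarters of a bridge, in either direction, has
bounded density with respect to the free walk.

Let $V$ be compact and let $V^r$ be its closed $r$-neighborhood. The
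preceding paragraph gives
\[
\Phi(Y,V^r)\le\liminf\Phi_n(Y_n,nV^r)\le\limsup\Phi_n(Y_n,nV^r)\le\Phi(Y,V).
\]
The probability that the $i$th walk avoids $nV^r$ is likewise squeezed
between $1-h_{V^r}(z_i)$ and $1-h_V(z_i)$. Letting $n\to\infty$ and then
$r\to0$ in Eq.~(\ref{avoid}), we obtain for all compact $V$
\begin{equation}\label{recover}
\E\,\Phi(Y,V)=\prod_{i=1}^s[1-h_V(z_i)] .
\end{equation}

For each list $z_1,\dots,z_s$, fix one such limit $Y$ in one reference
medium. Let $\Gamma$ be an independent subsequential limit of $\gamma^T/n$
in any medium. It satisfies Eq.~(\ref{recover}) with the single point $x$.
Hence
\[
\E\prod_i[1-h_\Gamma(z_i)]=\E\,\Phi(Y,\Gamma)=1-\E\,h_Y(x).
\]
The right side does not depend on $\Gamma$. This fixes all joint moments of
the bounded continuous function $h_\Gamma$, and therefore the law of
$\Gamma=\{h_\Gamma=1\}$.
\end{proof}

\begin{lemma}\label{limit}
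If $x_n/n\to x$, then $(\rho n)^{-1}\E_{x_n}I(\gamma,f_n)$ has a limit
$\mathcal I(x,f)$ that does not depend on the medium.
\end{lemma}

\begin{proof}
Write $c_\gamma(a,b)$ as a sum over excursions of the walk. Insert a
continuous cutoff $0\le\theta\le1$. It equals $1$ when $|a-b|\ge2\delta n$
and the excursion has diameter at most $Rn$. It vanishes when
$|a-b|\le\delta n$ or the diameter is at least $2Rn$. By
Lemma~\ref{short}(a), removing the short chords costs at most
$Cn\delta^{\alpha'}$ in the mean.

For the long excursions, let $B$ be a ball around $x_n$, of radius
comparable to $n$, that contains $\supp f_n$. Cut an excursion from $B$ at
its last visit $y$ to $B$ before it leaves $B(x_n,Rn/2)$. By reversibility,
the first parts that end at a given $y$ have total weight at most $1$. The
weight of the paths that go from $B$ to the outside of $2B$ without
returning is an effective conductance, at most $Cn$. Jumps from $2B$ beyond
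$3B$ are exponentially unlikely. The rest of the path must avoid $\gamma$.
By Eq.~(\ref{escape}), the mean weight of the long excursions is thus $n$
times a quantity that tends to zero as $R\to\infty$, uniformly for large
$n$.

The truncated sum is at most $C_\delta n$, by Eq.~(\ref{cond}), and depends
only on the ordered set $\gamma\cap B(x_n,3Rn)$. By Eq.~(\ref{couple}) we
may replace $\gamma$ by $\gamma^T$, killed at scale $Mn$, with a mean error
$C_\delta n\sqrt{R/M}$. So it suffices to prove the lemma for this truncated
sum, at fixed $\delta$, $R$ and $M$. Use the coupling of
Lemma~\ref{unique}, including also the indicators of the events in
Lemma~\ref{short}(b), for a sequence of diameter thresholds tending to zero
and with summable probabilities. Denote the limit of $\gamma^T/n$ again by
$\Gamma$.

The order along the path is determined by $\Gamma$. Suppose that
$a_n\prec b_n$, with rescaled limits $a\ne b$. Let $\Gamma_-$ and $\Gamma_+$
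be subsequential limits of the parts of the path before and after $a_n$.
Lemma~\ref{short}(b) gives $\Gamma_-\cap\Gamma_+=\{a\}$. Thus some continuum
in $\Gamma$ contains $x$ and $a$ but not $b$, while every continuum in
$\Gamma$ that contains $x$ and $b$ contains $a$. We take the first property
as the definition of $a\prec b$ on $\Gamma$. For distinct limit points it
agrees with the discrete order when $n$ is large.

Excursions of a single step are negligible in the presence of $\theta$. Cut
each other excursion at a uniformly chosen interior time. The truncated sum
becomes
\[
\sum_{z\notin\gamma^T}\E_z\Big[\theta\,\one_{a\prec b}\,
\frac{f_n(a)-f_n(b)}{\tau+\tau'-1}\Big],
\]
where two independent walks from $z$ hit $\gamma^T$ at $a$ and $b$, at times
$\tau$ and $\tau'$. Only $z\in B(x_n,3Rn)$ contribute. Multiplied by $n^2$,
the integrand is uniformly integrable, since
$\Prob(\tau+\tau'\le sn^2,\ |a-b|\ge\delta n)\le C_\delta s^2$. By
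Eq.~(\ref{hitconv}), the sum divided by $\rho n$ converges to
\[
\int d^3z\ \E_z\Big[\theta\,\one_{a\prec b}\,
\frac{f(a)-f(b)}{\tau+\tau'}\Big],
\]
with two Brownian motions stopped on $\Gamma$ and with the integrand set to
zero when $\theta=0$. This is a function of $\Gamma$ alone. Bounded
convergence and Lemma~\ref{unique} finish the proof.
\end{proof}

We can now identify the force correlations at large distances. Expand
$n^2Kg_n$ to second order. It is bounded, it is exponentially small away
from $\supp g_n$, and by Eq.~(\ref{cov}) it converges weakly to
$-\frac12\nabla^2g$. The convergence in Lemma~\ref{limit} is locally
uniform, because it holds along every sequence $x_n$.
Equation~(\ref{Dform}) therefore gives
\begin{equation}\label{scaling}
\frac{\cD(g_n,f_n)}{(\rho n)^2}\to
-\frac1{24}\int d^3x\ \nabla^2g(x)\,\mathcal I(x,f).
\end{equation}
The left side is bounded uniformly in the strengths $\kappa_x$, so we may
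average over them. This replaces $D$ by a periodic kernel $\overline D$.

For disjoint supports, $\cD(g,f)=-\sum_{a,b}D(a,b)g(a)f(b)$. Hence the
positive measures $(\rho n)^{-2}\sum_{a,b}\overline D(a,b)\delta_{(a/n,b/n)}$
converge vaguely, off the diagonal, to a measure that is the same for all
media. It is translation invariant by periodicity. It is rotation invariant
because a rotated medium is another medium of our class. It is homogeneous
of degree $2$ because the limit exists along real $n$. So it equals
$(A/4\pi^2)|x-y|^{-4}d^3x\,d^3y$ for a universal constant $0\le A<\infty$.
Equivalently,
\[
\nu_n=\frac n{\rho^2v}\sum_{a\in\text{cell}}\sum_b
\overline D(a,b)\,\delta_{(b-a)/n}\ \longrightarrow\
\frac A{4\pi^2}\,\frac{d^3r}{r^4}
\]
vaguely on $\mathbb R^3\setminus\{0\}$.

In particular, the sum of $\overline D(a,b)$ over $R\le|b-a|\le2R$ is at
most $C/R$. The regions $r<\delta$ and $r>1/\delta$ therefore contribute at
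most $C(\delta+1/n)$ to $\int\min(1,r^2)\,d\nu_n$. Take $n=1/k$ and use
$\int(1-\cos r_1)r^{-4}d^3r=\pi^2$. Uniformly in the direction of $k$, we
obtain
\begin{equation}\label{linear}
\frac1{2v}\sum_{a\in\text{cell}}\sum_b\overline D(a,b)\,
|e^{ik\cdot a}-e^{ik\cdot b}|^2=\frac{\rho^2k}4\,[A+o(1)] .
\end{equation}

We next show that $A>0$. If $A$ were zero, the same bounds would give
$\overline\cD(f_n,f_n)=o(n^2)$. Choose $0\le f\le1$ with $f(0)=1$, and start
$\gamma$ at a fixed site $x$. We claim that for any $\delta$ and $R$, and
large $n$, with probability at least $\frac34$,
\begin{equation}\label{segment}
\cE_{\gamma[a,b]}(f_n)\ge c_{\delta,R}\,n\quad
\text{for all $a\prec b$ in $B(x,Rn)$ with }|f_n(a)-f_n(b)|\ge\delta,
\end{equation}
in all sufficiently large boxes. Use Eq.~(\ref{couple}) and Lemma~\ref{hit}
at a scale $Mn$, with $M$ large and then $\epsilon$ small. The harmonic
extension $h$ of $f_n$ from $\gamma[a,b]$ is within $\delta/4$ of $f_n(a)$
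on $B(a,\epsilon n)$, and likewise near $b$. Let $\xi$ be the difference of
the uniform probability measures on these two balls. Then
$(h,Kh)\ge(h,\xi)^2/(\xi,G\xi)\ge c\delta^2\epsilon n$, which proves the
claim.

Apply the claim first to $a=x$ and the first vertex $b$ outside $\supp f_n$.
Since $\cE_Y$ increases with $Y$, we have
$\sum_{a\prec b}c_\gamma(a,b)[f_n(a)-f_n(b)]^2\ge c_1n$ with probability at
least $\frac34-o(1)$. Discard the pairs with $|f_n(a)-f_n(b)|<\delta$ and
those not contained in $B(x,Rn)$. By Lemma~\ref{short}(a) and the bound on
long excursions, their mean contribution is at most $c_1n/8$ for suitable
$\delta$ and $R$. So with probability at least $\frac14-o(1)$, the remaining
pairs have total conductance at least $c_1n/2$ and obey
Eq.~(\ref{segment}). Equation~(\ref{lower}) in boxes and Fatou's lemma give
$\cD(f_n,f_n)\ge cn^2$. Thus $A>0$.

It remains to pass from forces to displacements. Let $f_k$ be the Bloch wave
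that solves $(K^0f_k)(x)=w_xe^{ik\cdot x}$. By Eq.~(\ref{balance}),
$\sum_xw_xu_xe^{ik\cdot x}=\sum_aF_af_k(a)$. Equation~(\ref{theta}) and the
$\ell^1$ convergence of $D$ show that the limit in Eq.~(\ref{Sdef}) exists,
and that
\[
S(k)=\frac1{2v}\sum_{a\in\text{cell}}\sum_b
\overline D(a,b)\,|f_k(a)-f_k(b)|^2 .
\]
Let there be $s$ sites per cell. At small $k$ the Bloch matrix of $K^0$ has
one eigenvalue $(v/s)(k\cdot\Sigma k)[1+O(k)]$, whose eigenvector is
constant up to $O(k)$. The other eigenvalues stay away from zero. Hence
\[
f_k(x)=\frac{2e^{ik\cdot x}}{\rho k^2}\,[1+O(k)],
\]
also when $w_x$ carries a factor $1+O(k)$. Since $\overline D(a,\cdot)$ is
summable, the $O(k)$ term changes the square root of the left side of
Eq.~(\ref{linear}) by $O(k)$, which is negligible beside $\sqrt k$. So
$S(k)=[A+o(1)]k^{-3}$, which is Eq.~(\ref{main}) in our coordinates.

For Eq.~(\ref{real}), concentrate the weights $w$ on the translates of $x$.
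Since $|F_a|\le\frac14$, we have $S_L(k)\le Ck^{-4}$ in the Brillouin zone,
uniformly in $L$. This justifies the limit of the Fourier sum:
\[
\lim_{L\to\infty}\overline{(u_{x+r}-u_x)^2}
=\int_{BZ}\frac{d^3k}{(2\pi)^3}\,2(1-\cos k\cdot r)\,S(k).
\]
Substituting Eq.~(\ref{main}) gives Eq.~(\ref{real}) and completes the proof
of the Theorem.

We have shown that the ground state of a pinned 3-dimensional elastic medium
has $S(k)\sim Ak^{-3}$, with one value of $A$ for all lattices, springs and
pinning strengths allowed in Eq.~(\ref{H}). For these media, the
universality suggested by the two simulations of Ref.~\cite{MMZ} is exact.
Equation~(\ref{scaling}) expresses $A$ through the Brownian chords of the
continuum loop-erased walk; we have not evaluated it numerically. The
parabolic shape of the wells is used in the reduction to
Lemma~\ref{exact}. The proof therefore does not cover a cosine potential,
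the particular random bond models of Ref.~\cite{MMZ}, or positive
temperature, although the renormalization group predicts the same
coefficient in these cases.

\begin{thebibliography}{99}
\bibitem{early} J. Villain and J. F. Fernandez, Z. Phys. B {\bf 54}, 139
(1984); T. Nattermann, Phys. Rev. Lett. {\bf 64}, 2454 (1990);
S. E. Korshunov, Phys. Rev. B {\bf 48}, 3969 (1993).
\bibitem{GLD} T. Giamarchi and P. Le Doussal, Phys. Rev. Lett. {\bf 72},
1530 (1994); Phys. Rev. B {\bf 52}, 1242 (1995).
\bibitem{LWC} P. Le Doussal, K. J. Wiese and P. Chauve, Phys. Rev. E
{\bf 69}, 026112 (2004).
\bibitem{HW} C. Husemann and K. J. Wiese, arXiv:1707.09802.
\bibitem{MMZ} D. McNamara, A. A. Middleton and C. Zeng, Phys. Rev. B
{\bf 60}, 10062 (1999), arXiv:cond-mat/9905058. Their coefficient is
normalized to be twice the one used here; see Ref.~\cite{LWC}.
\bibitem{NR} J. D. Noh and H. Rieger, Phys. Rev. Lett. {\bf 87}, 176102
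(2001).
\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas and R. Peled, \emph{Minimal
surfaces in random environment}, arXiv:2401.06768.
\bibitem{zono} F. Vallentin, arXiv:math/0402053; S. T. McCormick, B. Peis,
R. Scheidweiler and F. Vallentin, arXiv:2004.07574.
\bibitem{Shephard} G. C. Shephard, Canad. J. Math. {\bf 26}, 302 (1974).
\bibitem{dJS} R. de Jong and F. Shokrieh, \emph{Tropical moments of tropical
Jacobians}, arXiv:1810.02639.
\bibitem{depin} O. Narayan and A. A. Middleton, Phys. Rev. B {\bf 49}, 244
(1994); A. A. Fedorenko, P. Le Doussal and K. J. Wiese, J. Stat. Phys.
{\bf 133}, 805 (2008); K. J. Wiese and A. A. Fedorenko, Phys. Rev. Lett.
{\bf 123}, 197601 (2019).
\bibitem{Kozma} G. Kozma, Acta Math. {\bf 199}, 29 (2007).
\bibitem{SS} A. Sapozhnikov and D. Shiraishi, Probab. Theory Relat. Fields
{\bf 172}, 615 (2018).
\bibitem{Cai} G. Cai, \emph{The Brownian loop-catcher}, arXiv:2607.18070.
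\bibitem{CLS} G. Cai, X. Li and D. Shiraishi, \emph{Characterization and
scaling limit of three-dimensional loop-erased random walk and random-walk
loop-catchers}, arXiv:2610.12047.
\bibitem{univ} \emph{Universality of loop-erased random walks, uniform
spanning trees and random walk loop-catchers in three dimensions},
arXiv:2612.24071.
\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}
(Cambridge University Press, 2016), Chaps. 2, 4 and 10.
\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern
Introduction} (Cambridge University Press, 2010), Chap. 9.
\bibitem{CKS} E. A. Carlen, S. Kusuoka and D. W. Stroock, Ann. Inst. H.
Poincar\'e Probab. Statist. {\bf 23}, 245 (1987).
\bibitem{KU} T. Kazami and K. Uchiyama, Trans. Amer. Math. Soc. {\bf 360},
6065 (2008).
\end{thebibliography}

\end{document}
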